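\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{}[section]
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hg}{h^0_{\mathrm{gen}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Sn}{{\mathfrak S}_n}

\title{Stable vector bundles with many sections in every twist.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $C$ be a smooth connected projective curve of genus $g\ge 2$ over an algebraically closed field. The generic number of sections of a vector bundle $E$ on $C$ is
$$\hg(E)=\min\{h^0(E\otimes L)\ :\ L\in \Pic^0(C)\}.$$
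This number is zero for a line bundle of degree at most $g-1$. Raynaud \cite{R} showed that it is also zero for a semistable bundle of rank two and slope at most $g-1$, and that the same statement fails in higher rank. In slope $g-1$, the bundles with $\hg(E)>0$ are those without a theta divisor. They give the base points of the determinant line bundle on the moduli space of bundles with fixed determinant.

For an integer $t\ge 0$, the size of the failure is measured by
$$R(C,t)=\sup\left\{\frac{\hg(E)}{\rk E}\ :\ E \text{ semistable of slope at most } g-1-t\right\}.$$

Bundles without a theta divisor are surveyed in \cite{Be, P3}. For $\ell\ge 2$ prime to the characteristic, Raynaud constructed a semistable bundle of rank $\ell^g$ and slope $g/\ell$ with $\hg\ge 1$. Further examples appear in \cite{P1, P2, A, S, H}, where the aim is to find one section in each twist. An exact count is known for the restriction to $C$ of a semihomogeneous bundle on the Jacobian of slope $x\Theta$, $0<x\le 1$. Over ${\mathbb C}$ it has $\hg/\rk=x^g$ by \cite{JP}, which is less than $1/e$ when the slope on $C$ is $g-1$. In the other direction, Clifford's theorem for semistable bundles (see \cite{BGN}) gives $R(C,0)\le (g+1)/2$. To our knowledge, it has remained open whether $R(C,0)$ is bounded independently of the genus, and even whether it can exceed one. We show that it is unbounded and find its order of growth, which is the same for all curves.

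\begin{Thm}\label{main} {\bf Theorem}
On every curve $C$ of genus $g\ge 185$, in any characteristic, there is a stable vector bundle $E$ of slope $g-1$ such that
$$h^0(E\otimes L)\ge \frac{\sqrt g}{123}\,\rk E\qquad\text{for all } L\in \Pic^0(C).$$
\end{Thm}

\begin{Thm}\label{profile} {\bf Theorem}
There are absolute constants $c,A>0$ such that, for every curve $C$ of genus $g\ge 2$ and every integer $t$ with $0\le t\le g/2-1$,
$$c\,\sqrt g\ e^{-At^2/g}\ \le\ R(C,t)\ \le\ \sqrt g\ e^{-t^2/g}.$$
\end{Thm}

\begin{Thm} {\bf Remark}
The main point is the construction behind the lower bounds. The upper bound is a short complement, included to show that the construction has the right order. We do not determine the optimal constants. On a generic curve of characteristic zero, the bundle in \ref{main} can be taken to be an explicit elementary transformation of a sum of copies of one line bundle. Its rank is the number of standard Young tableaux of a square shape.
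\end{Thm}

\section{Background on subspaces and reducible curves}

Fix an odd integer $a\ge 3$ and write
$$n=a^2=2m+1.$$
Let $S$ be the irreducible representation of the symmetric group $\Sn$ whose Young diagram is the $a\times a$ square, and let $r=\dim S$. This representation is self-dual and defined over ${\mathbb Q}$. Over ${\mathbb C}$ we give it an invariant Hermitian product. We write $\Pi_U$ for the orthogonal projection onto a subspace $U$, and we set $\|X\|^2=\tr(XX^*)$ for an endomorphism $X$. For $i=1,\dots,2m$, let $K_i\subset S$ be the subspace fixed by the transposition $(i\ n)$.

The content of the box in row $i$ and column $j$ of a Young diagram is $j-i$. We denote the contents of the boxes of the square by $c_1,\dots,c_n$.

\begin{Thm}\label{JM} {\bf Lemma}
Each $K_i$ has dimension $r/2$, and $\sum_{i=1}^{2m}\Pi_{K_i}=m\cdot \mathrm{Id}$.
\end{Thm}

\begin{proof}
The Jucys--Murphy element $\sum_{i<n}(i\ n)$ multiplies the vector of Young's basis attached to a standard tableau by the content of the box containing $n$ (see \cite{OV}). In a square this box is always $(a,a)$, so the element acts on $S$ as zero. Transpositions are conjugate, so each has trace zero. Both claims now follow from $\Pi_{K_i}=(1+(i\ n))/2$.
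\end{proof}

For two subspaces of $S$ of the same dimension $u$, set
$$\dist(U,U')=u-\dim (U\cap U').$$
This is a distance on the Grassmannian $\Gr(u,S)$. For every subspace $K$ one has $\dim(U\cap K)\le \dim (U'\cap K)+\dist(U,U')$.

\begin{Thm}\label{proj} {\bf Lemma}
If $U,U'\in\Gr(u,S)$ and $K\subset S$ is any subspace, then
$$\|\Pi_U-\Pi_{U'}\|^2\le 2\dist(U,U'),$$
$$\dim (U\cap K)\le \tr(\Pi_K\Pi_{U'})+\tfrac12\|\Pi_U-\Pi_{U'}\|^2.$$
\end{Thm}

\begin{proof}
We have $\frac12\|\Pi_U-\Pi_{U'}\|^2=u-\tr(\Pi_U\Pi_{U'})=\tr(\Pi_U(1-\Pi_{U'}))$. If $X$ is positive semidefinite, then $\tr(\Pi_WX)$ increases with the subspace $W$. Taking $X=\Pi_{U'}$ gives $\tr(\Pi_U\Pi_{U'})\ge\dim (U\cap U')$, which is the first inequality. For the second, put $W=U\cap K$. Then
\begin{align*}
\dim W&=\tr(\Pi_W\Pi_{U'})+\tr(\Pi_W(1-\Pi_{U'}))\\
&\le \tr(\Pi_K\Pi_{U'})+\tr(\Pi_U(1-\Pi_{U'})).\qedhere
\end{align*}
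\end{proof}

The degree of a map from a curve to $\Gr(u,S)$ is minus the degree of the pull-back of the tautological subbundle.

\begin{Thm}\label{deg} {\bf Lemma}
Let $Z$ be a connected projective nodal curve and $\varphi:Z\to \Gr(u,S)$ a map of degree $\delta$. Then $\dist(\varphi(P),\varphi(Q))\le\delta$ for all $P,Q\in Z$.
\end{Thm}

\begin{proof}
The degree on each component is non-negative. By the triangle inequality we may therefore assume that $Z$ is irreducible and, after normalizing, smooth. Let $U\subset S\otimes\cO_Z$ be the subbundle defined by $\varphi$. The map $U\to (S/\varphi(P))\otimes\cO_Z$ vanishes at $P$. Its image $I$ is then a subsheaf of a sum of copies of $\cO_Z(-P)$, so $\deg I\le-\rk I$. Its kernel lies in a trivial bundle and has degree at most zero. Hence $\rk I\le\delta$. Finally, $\rk I$ is at least the rank of the map at $Q$, which is $\dist(\varphi(P),\varphi(Q))$.
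\end{proof}

Marcus, Spielman and Srivastava \cite{MSS} proved that for every $d\ge3$ and every even number of vertices there is a $d$-regular bipartite graph, possibly with multiple edges, whose second largest adjacency eigenvalue is at most $2\sqrt{d-1}$. Let $\Gamma$ be such a graph with $d=6$ and $16m$ vertices. It is connected. For a function $v\mapsto X_v$ from its vertices to a Hermitian space, with average $\bar X$, the eigenvalue bound says that
\begin{equation}\label{poincare}
(6-2\sqrt5)\sum_v\|X_v-\bar X\|^2\le\sum_{\text{edges }vw}\|X_v-X_w\|^2.
\end{equation}

\begin{Thm}\label{curve} {\bf Definition}
Assume that $g\ge 46m+1$. For each vertex $v$ of $\Gamma$ take a smooth complex curve $Y_v$. One of these has genus $g-46m-1$ and the others are rational. Join $Y_v$ to $Y_w$ by one node for each edge $vw$. Divide the vertices into sets $B_1,\dots,B_{2m}$ of eight elements. For each $i$, add a smooth rational curve $T_i$ that meets each $Y_v$, $v\in B_i$, in one new node, and mark a point $P_i\in T_i$ different from the nodes. We call the resulting stable pointed curve $(C_0,P_1,\dots,P_{2m})$.
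\end{Thm}

This curve has $18m$ components and $48m+16m$ nodes, so its arithmetic genus is $g$.

\section{Outline of the proof}

Given distinct points $P_1,\dots,P_{2m}$ on a curve $C$ of characteristic zero, define
\begin{equation}\label{defF}
F=\ker\Big(S\otimes\cO_C\longrightarrow\bigoplus_{i=1}^{2m}(S/K_i)\otimes\cO_{P_i}\Big).
\end{equation}
By \ref{JM}, this bundle has rank $r$ and slope $-m$. The proof compares its behavior on two kinds of curves.

On $\PP^1$, the bundle $F$ is a sum of line bundles whose degrees spread over a range of order $\sqrt m$. The summands of large degree give a twist of $F$ many more sections than its Euler characteristic predicts. These sections come from invariant tensors, by a formula that makes sense on any curve. A semicontinuity argument then shows that the excess of sections is present for every curve and every twist.

On a generic curve of genus at least $46m+1$, however, $F$ is stable. We check this by following a destabilizing subbundle to a reducible curve, a strategy used for coherent subsystems in \cite{T}. Our curve is the one in \ref{curve}, and we take the limit as a stable map to a Grassmannian, as in \cite{PR}. Constant maps are excluded because the $\Pi_{K_i}$ add up to a scalar, which is the easy half of King's criterion \cite{K}. For other maps, \eqref{poincare} shows that the degree exceeds what can be gained at the marked points. This is a discrete form of the comparison between the first eigenvalue of the Laplacian and the degree of a holomorphic map in \cite{BLY, AGL}.

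Taking $m$ proportional to $g$ gives the lower bounds for a generic curve. They pass to all curves by semistable reduction. The upper bound is independent of the rest and is proved in the last section.

\section{The vector bundles and their sections}

Until \ref{special}, the ground field is algebraically closed of characteristic zero. We write $x_+=\max(x,0)$.

Let $\pi:(\PP^1)^n\to\PP^n$ be the quotient by $\Sn$. It is finite and flat, and $\pi^*\cO(1)=\cO(1,\dots,1)$. The sheaf
$$\cS=(\pi_*\cO\otimes S)^{\Sn}$$
is a direct summand of $\pi_*\cO\otimes S$, and it is locally free of rank $r$. By the K\"unneth formula, no twist of $\cS$ has cohomology in degrees $1,\dots,n-1$. By Horrocks' criterion \cite{Ho}, a bundle with this property is a sum of line bundles. Write
$$\cS=\bigoplus_{j=1}^r\cO_{\PP^n}(-e_j),\qquad z_j=m-e_j.$$
The $e_j$ are the numbers of descents of the standard tableaux of square shape (compare \cite{RSW}), although we shall not need this.

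Let $s\ge1$ and $H=H^0(\cO_{\PP^1}(s-1))$. Then
$$H^0(\cS(s-1))=(H^{\otimes n}\otimes S)^{\Sn}$$
is the Schur functor of the square applied to $H$. The hook length and hook content formulas (see \cite[\S 7.21]{St}) give
\begin{equation}\label{hook}
h^0(\cS(s-1))=\frac{r}{n!}\prod_{i=1}^n(s+c_i).
\end{equation}
For $s=0$ both sides vanish. In particular, all the $e_j$ are non-negative.

\begin{Thm}\label{sections} {\bf Proposition}
Let $C$ be any smooth curve of genus $g$ and let $F$ be as in \eqref{defF}. For every integer $t$ and every line bundle $L$ of degree $g-1+m-t$, the bundle $F\otimes L$ has slope $g-1-t$ and
$$h^0(F\otimes L)\ge\sum_{j=1}^r(z_j-t)_+.$$
\end{Thm}

\begin{proof}
Put $s=m-t$, so that the right hand side is $\sum_j(s-e_j)_+$. We may assume that $s\ge1$. Let $H$ be a vector space of dimension $s$. For ${\bf f}=(f_1,\dots,f_{2m})\in (H^*)^{2m}$, define
$$N({\bf f})=\{w\in H\otimes S\ :\ (f_i\otimes 1)(w)\in K_i\ \text{ for all } i\}.$$
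By Riemann--Roch, we can identify $H$ with a subspace of $H^0(L)$. If $f_i$ is evaluation at $P_i$, in some trivialization of the fiber of $L$, then $N({\bf f})\subset H^0(F\otimes L)$. So it is enough to prove that
\begin{equation}\label{Nf}
\dim N({\bf f})\ge\sum_j(s-e_j)_+\qquad\text{for every }{\bf f}.
\end{equation}
This statement no longer involves $C$.

An element of $(H^{\otimes n}\otimes S)^{\Sn}$ is an $\Sn$-equivariant multilinear map $\tau:(H^*)^n\to S$. Consider
$$\Phi_{\bf f}:(H^{\otimes n}\otimes S)^{\Sn}\longrightarrow H\otimes S,\qquad \tau\longmapsto \tau(f_1,\dots,f_{2m},\,\cdot\,).$$
The transposition $(i\ n)$ fixes the $n$-tuple $(f_1,\dots,f_{2m},f_i)$, so the value of $\tau$ on this $n$-tuple lies in $K_i$. Thus the image of $\Phi_{\bf f}$ is contained in $N({\bf f})$. On the affine space $(H^*)^{2m}$, a generic point minimizes $\dim N({\bf f})$ and maximizes the rank of $\Phi_{\bf f}$. It follows that
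$$\dim N({\bf f})\ge \rk\Phi_{{\bf f}'}\qquad\text{for all }{\bf f}\text{ and }{\bf f}'.$$

To choose ${\bf f}'$, identify $H$ with $H^0(\cO_{\PP^1}(s-1))$ and take the evaluations at distinct points $y_1,\dots,y_{2m}$ of $\PP^1$. Let $\iota:\PP^1\to(\PP^1)^n$ be the map $y\mapsto(y_1,\dots,y_{2m},y)$. Then $\pi\iota$ embeds $\PP^1$ as a line in $\PP^n$, and $\Phi_{{\bf f}'}$ is the composition
$$H^0(\PP^n,\cS(s-1))\longrightarrow H^0(\PP^1,(\iota^*\pi^*\cS)(s-1))\longrightarrow H\otimes S.$$
The first arrow is onto, because $\cS$ is a sum of line bundles. The second is induced by the natural map $\pi^*\cS\to S\otimes\cO$. That map is an isomorphism wherever $\Sn$ acts freely, in particular at the generic point of $\iota(\PP^1)$. So the second arrow is injective, and
$$\rk\Phi_{{\bf f}'}=\sum_j h^0(\cO_{\PP^1}(s-1-e_j))=\sum_j(s-e_j)_+.$$
This proves \eqref{Nf}.
\end{proof}

To estimate the sum in \ref{sections}, choose $j$ uniformly in $\{1,\dots,r\}$ and regard $z=z_j$ as a random variable, with expectation denoted by $\EE$. The sum is then $r\,\EE(z-t)_+$. The last assertion of the next lemma amounts to a result of Brenti \cite{Br} on real roots. We include a proof.

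\begin{Thm}\label{bernoulli} {\bf Lemma}
The variable $z$ has mean zero and variance $\sigma^2=m/6$. Up to an additive constant, it is distributed as a sum of independent variables with values in $\{0,1\}$.
\end{Thm}

\begin{proof}
For large $s$ we have $h^0(\cO_{\PP^n}(s-1-e_j))=\frac1{n!}\prod_{i=-m}^m(s+z_j+i)$. So \eqref{hook} gives an identity of polynomials in $s$,
$$\EE\prod_{i=-m}^{m}(s+z+i)=\prod_{i=1}^n(s+c_i).$$
The contents of the square satisfy $\sum c_i=0$ and $\sum c_i^2=n(n-1)/6$, while $\sum_{i=-m}^mi^2=n(n^2-1)/12$. The coefficient of $s^{n-1}$ gives $\EE z=0$. The coefficient of $s^{n-2}$ gives
$$\binom n2\EE z^2-\frac{n(n^2-1)}{24}=-\frac{n(n-1)}{12}.$$
Hence $\EE z^2=(n-1)/12=m/6$.

Now number the boxes row by row, so that the first $k$ of them form a Young diagram for every $k$. Put
$$p_k(s)=\prod_{i\le k}(s+c_i),\qquad G_k(x)=p_k\Big(x\frac d{dx}\Big)\frac1{1-x}.$$
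The only pole of the rational function $G_k$ is at $x=1$, and it has order $k+1$. The expansion of $G_k$ at zero is $\sum_{s\ge0}p_k(s)x^s$, and its expansion at infinity is $-\sum_{s\ge1}p_k(-s)x^{-s}$. Suppose that the first $k\ge1$ boxes occupy $b$ rows and $b'$ columns. Their contents then take exactly the values $1-b,\dots,b'-1$. So $G_k$ vanishes to order $b$ at zero and to order $b'$ at infinity. It has $\nu_k=k+1-b-b'$ other zeros, counted with multiplicity.

We claim that these other zeros are real and negative. This holds for $k=1$, as $\nu_1=0$. Assume it for $k$ and write $\gamma=c_{k+1}$. Then $-b\le \gamma\le b'$. Moreover $\gamma=-b$ exactly when the new box starts a row, and $\gamma=b'$ exactly when it starts a column. On $(-\infty,0)$, the function $(-x)^\gamma G_k(x)$ therefore tends to zero at the origin unless a row is started. It tends to zero at $-\infty$ unless a column is started. Let $\epsilon=1$ if a row or a column is started, and $\epsilon=0$ otherwise. By Rolle's theorem, the derivative of this function has at least $\nu_k+1-\epsilon=\nu_{k+1}$ negative zeros. They are zeros of $G_{k+1}=xG_k'+\gamma G_k$, and the claim follows.

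By \eqref{hook}, the function $G_n$ is a constant multiple of $\sum_jx^{e_j+1}/(1-x)^{n+1}$. Therefore
$$\frac1r\sum_jx^{e_j}=x^{a-1}\prod_i\big(q_i+(1-q_i)x\big)$$
for some real numbers $0<q_i<1$. Up to a constant, $z$ is thus distributed as a sum of independent variables equal to $1$ with probability $q_i$ and to $0$ otherwise.
\end{proof}

\begin{Thm}\label{estimate} {\bf Lemma}
One has $\EE z_+\ge\sigma/\sqrt{18}$. If $\sigma\ge24$ and $0\le t\le\sigma^2/6$, then
$$\EE(z-t)_+\ge\tfrac23\,e^{-960}\,\sigma\, e^{-60t^2/\sigma^2}.$$
\end{Thm}

\begin{proof}
Let $v_i=q_i(1-q_i)$, so that $\sum v_i=\sigma^2\ge2/3$. Adding the fourth cumulants of the independent summands gives
$$\EE z^4=3\sigma^4+\sum v_i(1-6v_i)\le3\sigma^4+\sigma^2\le\tfrac92\sigma^4.$$
By H\"older's inequality, $\sigma^2\le(\EE|z|)^{2/3}(\EE z^4)^{1/3}$. Since $\EE z_+=\frac12\EE|z|$, the first bound follows.

For the second, let $\psi(\theta)=\log\EE e^{\theta z}$. It is non-negative because $\EE z=0$. Consider the probability with density $e^{\theta z-\psi(\theta)}$ with respect to the original one. For this probability, $z$ has mean $\psi'(\theta)$ and variance $\psi''(\theta)$, and the summands are still independent. The third cumulant of a variable with values in $\{0,1\}$ is at most its variance in absolute value. Hence $|\psi'''|\le\psi''$, and so
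$$\sigma^2/3\le\psi''(\theta)\le3\sigma^2\qquad\text{for }0\le\theta\le1.$$

Put $y=t+4\sigma$ and $\theta=3y/\sigma^2$. Our assumptions give $\theta\le1$, and therefore $y\le\psi'(\theta)\le9y$. By Chebyshev's inequality, the event $|z-\psi'(\theta)|\le3\sigma$ has new probability at least $2/3$. On this event $t+\sigma\le z\le10y$, so its original probability is at least $\frac23e^{-10\theta y}$. Thus $\EE(z-t)_+\ge\frac23\sigma e^{-30y^2/\sigma^2}$. To finish, use $y^2\le2t^2+32\sigma^2$.
\end{proof}

We turn to stability.

\begin{Thm}\label{stable} {\bf Proposition}
If $g\ge46m+1$ and $(C,P_1,\dots,P_{2m})$ is a generic pointed curve of genus $g$, then $F$ is stable.
\end{Thm}

\begin{proof}
The construction of $F$ is defined over ${\mathbb Q}$ and works in families. Stability is an open condition and the moduli space of pointed curves is irreducible. So we need only one smooth pointed curve, over some algebraically closed field of characteristic zero, on which $F$ is stable. Take the geometric generic fiber $C$ of a one-parameter smoothing over ${\mathbb C}$ of the pointed curve $C_0$ of \ref{curve}.

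Suppose that $F$ is not stable. A subbundle of $F$ of rank $u$ has the form $U\cap F$, where $U$ is a subbundle of $S\otimes\cO_C$. If $\deg U=-\delta$, then
$$\deg(U\cap F)=-\delta-2mu+\sum_i\dim(U_{P_i}\cap K_i).$$
So for some $0<u<r$ there is a map $\varphi:C\to\Gr(u,S)$, of some degree $\delta$, with
\begin{equation}\label{destab}
\sum_i\dim(\varphi(P_i)\cap K_i)\ge mu+\delta.
\end{equation}
After a finite base change, $\varphi$ has a limit in the space of pointed stable maps (see \cite{FP}). The limit is a map $\varphi:C_0'\to\Gr(u,S)$ of degree $\delta$ from a pointed nodal curve whose stabilization is $C_0$. By semicontinuity, it still satisfies \eqref{destab}.

The map $C_0'\to C_0$ contracts some trees of rational curves. Assign each tree to one component of $C_0$ through its image point. This divides $C'_0$ into connected curves $Y'_v$ and $T'_i$ without common components, and $P_i\in T'_i$. Two of these curves meet whenever the corresponding components of $C_0$ do. Let $\delta_v$ and $\delta'_i$ be the degrees of $\varphi$ on $Y'_v$ and on $T'_i$, so that
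$$\delta=\sum_v\delta_v+\sum_i\delta'_i.$$
For $v\in B_i$, choose a point $Q_v\in Y'_v\cap T'_i$. Write $U_v=\varphi(Q_v)$ and $\Pi_v=\Pi_{U_v}$.

Applying \ref{deg} to $T'_i$, we get $\dim(\varphi(P_i)\cap K_i)\le\dim(U_v\cap K_i)+\delta'_i$ for every $v\in B_i$. Average over $B_i$ and substitute in \eqref{destab}. The result is
\begin{equation}\label{lower}
\frac18\sum_i\sum_{v\in B_i}\dim(U_v\cap K_i)\ge mu+\sum_v\delta_v.
\end{equation}

Now fix a vertex $w$ and apply the second inequality of \ref{proj} with $U'=U_w$. By \ref{JM}, $\sum_i\tr(\Pi_{K_i}\Pi_w)=mu$. So the left hand side of \eqref{lower} is at most
$$mu+\frac1{16}\sum_v\|\Pi_v-\Pi_w\|^2.$$
The average of this expression over all $w$ is $mu+\frac18\sum_v\|\Pi_v-\bar\Pi\|^2$, where $\bar\Pi$ is the average of the $\Pi_v$. Hence
$$8\sum_v\delta_v\le\sum_v\|\Pi_v-\bar\Pi\|^2.$$
For an edge $vw$, the curve $Y'_v\cup Y'_w$ is connected. So \ref{proj} and \ref{deg} give $\|\Pi_v-\Pi_w\|^2\le2(\delta_v+\delta_w)$. Each vertex lies on six edges, and \eqref{poincare} yields
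$$8(6-2\sqrt5)\sum_v\delta_v\le12\sum_v\delta_v.$$
Since $8(6-2\sqrt5)>12$, all the $\delta_v$ vanish.

As $\Gamma$ is connected, all the $U_v$ are then equal to one subspace $W$, and \eqref{lower} becomes
$$\sum_i\dim(W\cap K_i)\ge mu=\sum_i\tr(\Pi_{K_i}\Pi_W).$$
The Hermitian operator $\Pi_W\Pi_{K_i}$ on $W$ has its eigenvalues in $[0,1]$. Its eigenspaces for $1$ and $0$ are $W\cap K_i$ and $W\cap K_i^\perp$. The last inequality leaves no room for other eigenvalues. So $W=(W\cap K_i)\oplus(W\cap K_i^\perp)$, and $W$ is invariant under $(i\ n)$ for every $i$. These transpositions generate $\Sn$. Since $0<u<r$, this contradicts the irreducibility of $S$.
\end{proof}

\begin{Thm}\label{special} {\bf Proposition}
Let $C$ be any smooth curve of genus $g\ge46m+1$ over an algebraically closed field ${\bf k}$, and let $t\ge0$ be an integer. Then $C$ carries a stable bundle $E$ of slope $g-1-t$ with
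$$\hg(E)\ge\EE(z-t)_+\cdot\rk E.$$
\end{Thm}

\begin{proof}
Call a smooth curve of genus $g$ good if, over the algebraic closure of its ground field, it has a semistable bundle of rank $r$ and slope $g-1-t$ with $\hg\ge r\,\EE(z-t)_+$. By \ref{sections} and \ref{stable}, a generic curve of characteristic zero is good.

Consider a smooth family of curves over a discrete valuation ring, with good generic fiber. After a finite extension, the bundle in the definition lives on the generic fiber. By Langton's theorem (\cite{L}, and \cite[\S5]{M} for an arbitrary base), it extends to a vector bundle on the family that is semistable on the special fiber. The relative $\Pic^0$ is smooth over the base, so its generic fiber is dense. By semicontinuity, the lower bound on $h^0$ holds for every twist on the special fiber as well. So the special fiber is good.

Let $\Lambda$ be ${\bf k}$ in characteristic zero, and the ring of Witt vectors of ${\bf k}$ otherwise. The universal deformation of $C$ is a smooth curve over the regular local ring $\Lambda[[x_1,\dots,x_{3g-3}]]$. Its generic fiber is a generic curve of characteristic zero. Setting the members of a regular system of parameters equal to zero one at a time, we reach $C$ by a sequence of specializations over discrete valuation rings. Hence $C$ is good.

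Finally, $\hg$ is subadditive in exact sequences. So for at least one of the stable factors in a Jordan--H\"older filtration of a semistable bundle, the ratio $\hg/\rk$ is at least as large as for the bundle itself.
\end{proof}

We can now prove the lower bounds. Given $g\ge185$, let $a$ be the largest odd integer with $23(a^2-1)+1\le g$. Then $a\ge3$ and $g\ge46m+1$. By maximality,
$$g\le23\big((a+2)^2-1\big)\le69(a^2-1)=828\,\sigma^2.$$
By \ref{special} with $t=0$ and \ref{estimate}, there is a stable bundle $E$ of slope $g-1$ with
$$\frac{\hg(E)}{\rk E}\ge\sqrt{\frac{g}{828\cdot18}}\ge\frac{\sqrt g}{123}.$$
This is Theorem \ref{main}.

For the lower bound in Theorem \ref{profile}, assume first that $g\ge5\cdot10^5$ and $t\le g/5000$. Then $\sigma\ge24$ and $t\le\sigma^2/6$. The bound follows from \ref{special}, \ref{estimate} and the inequality $\sigma^2\ge g/828$.

In the remaining cases, use Raynaud's bundle from the Introduction, with $\ell\in\{2,3\}$ prime to the characteristic. Its slope is at most $g/2\le g-1-t$, so $R(C,t)\ge3^{-g}$. If $t>g/5000$, this exceeds $\sqrt g\,e^{-At^2/g}$ once $A$ is a large enough absolute constant. The finitely many pairs $(g,t)$ with $g<5\cdot10^5$ are covered by decreasing $c$.

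\section{The upper bound}

Let $E$ be a semistable bundle of slope at most zero on $C$, in any characteristic. For an integer $d$, let $h_d$ be the minimum of $h^0(E\otimes L)$ over $L\in\Pic^d(C)$, and put $\rho_d=h_d-h_{d-1}$. Then $h_d=0$ for $d<0$, and $0\le\rho_d\le\rk E$ for all $d$.

\begin{Thm}\label{growth} {\bf Lemma}
For every $d$, one has $(d+1)\rho_{d+1}\ge(2g-1-d)\rho_d+2h_d$.
\end{Thm}

\begin{proof}
Fix $P\in C$, and let ${\mathcal P}$ be the Poincar\'e bundle on $C\times\Pic^d(C)$ that is trivial on $\{P\}\times\Pic^d(C)$. We write $p_1,p_2$ for the projections of a product. Choose a map $\alpha:{\mathcal A}\to{\mathcal B}$ of vector bundles on $\Pic^d(C)$ that computes the direct images of $p_1^*E\otimes{\mathcal P}$ after any base change. Its kernel $\cH$ has rank $h_d$. Both $\cH$ and the image ${\mathcal I}$ of $\alpha$ are torsion free, so they are locally free outside a closed set $Z$ of codimension at least two.

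Take generic $L\in\Pic^{d+1}(C)$ and $M\in\Pic^{d-1}(C)$, and consider
$$\varphi_-,\varphi_+:C\to\Pic^d(C),\qquad\varphi_-(Q)=L(-Q),\quad\varphi_+(Q)=M(Q).$$
Both curves avoid $Z$ and meet the open set where $\alpha$ has maximal rank. The map $\varphi_\pm^*{\mathcal I}\to\varphi_\pm^*{\mathcal B}$ is then generically injective, hence injective. So $\varphi_\pm^*\cH$ is the kernel of $\varphi_\pm^*\alpha$. With $\Delta$ the diagonal of $C\times C$, our normalization of ${\mathcal P}$ gives
$$\varphi_-^*\cH=p_{2*}\big(p_1^*(E\otimes L)(-\Delta)\big)\otimes\cO(P),$$
$$\varphi_+^*\cH=p_{2*}\big(p_1^*(E\otimes M)(\Delta)\big)\otimes\cO(-P).$$

The first direct image is the kernel of $H^0(E\otimes L)\otimes\cO_C\to E\otimes L$. The image of this map has rank $\rho_{d+1}$. By semistability, its degree is at most $(d+1)\rho_{d+1}$. Thus
$$\deg\varphi_-^*\cH\ge-(d+1)\rho_{d+1}+h_d.$$
The second direct image contains $H^0(E\otimes M)\otimes\cO_C$. The quotient is a subsheaf of rank $\rho_d$ of $E\otimes M\otimes\omega_C^{-1}$. Thus
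$$\deg\varphi_+^*\cH\le-(2g-1-d)\rho_d-h_d.$$
The two degrees are equal. Indeed, they are the degrees of $\det\cH$ on two curves exchanged by a reflection of $\Pic^d(C)$, and translations and $-1$ act trivially on the N\'eron--Severi group of an abelian variety. The lemma follows.
\end{proof}

For $0\le j\le g-1$, put
$$w_j=\prod_{i=1}^j\frac{g-i}{g+i}=\binom{2g-1}{g-1-j}\Big/\binom{2g-1}{g-1}.$$
Applying \ref{growth} with $d=g-2,\dots,g-1-j$ gives
$$\rho_{g-1-j}\le w_j\,\rho_{g-1}\le w_j\rk E.$$
The factors in $w_j$ decrease with $i$, so $w_{t+j}\le w_tw_j$. The inequality $(1-x)/(1+x)\le e^{-2x}$ for $0\le x\le 1$ gives $w_t\le e^{-t^2/g}$. From $\binom{2g}g\ge4^g/(2\sqrt g)$ we get
$$\sum_{j=0}^{g-1}w_j=2^{2g-2}\Big/\binom{2g-1}{g-1}\le\sqrt g.$$
Therefore, for $0\le t\le g-1$,
$$h_{g-1-t}=\sum_{j=t}^{g-1}\rho_{g-1-j}\le\sqrt g\ e^{-t^2/g}\,\rk E.$$
Every semistable bundle of slope at most $g-1-t$ is the twist of such an $E$ by a line bundle of degree $g-1-t$. This gives the upper bound and completes the proof of Theorem \ref{profile}.

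\end{document}
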